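\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}

\def\CC{{\mathbb C}}
\def\EE{{\mathbb E}}
\def\GG{{\mathbb G}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\Sp{{\mathbb S}}
\def\OO{{\mathcal O}}
\def\Xcal{{\mathcal X}}
\def\bM{\bar{M}}
\def\bR{\bar{R}}
\def\ram{{\rm ram}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\bf Definition}

\begin{document}

\title[Spinors and Prym Curves of Genus Eleven]
{The Spinor Variety and the Moduli Space \\ of Prym Curves of Genus Eleven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a general Prym curve of genus $11$ we attach a fourfold that parametrizes
maps from its Prym-canonical model to the ten-dimensional spinor variety.
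We prove that this fourfold is log Calabi-Yau and that its volume form takes
values in the canonical bundle of the moduli space $\bR_{11}$. It follows that
$\bR_{11}$ has non-negative Kodaira dimension, and so is not uniruled.
\end{abstract}
\maketitle

\begin{section}{Introduction}
Effective divisors on a moduli space of curves can be produced by attaching a
second variety to each curve and taking the Hodge class of the resulting family.
Farkas \cite{Fa} did this with Brill-Noether curves, and van der Geer and
Kouvidakis \cite{GK} with the trace curve of a pencil and its Prym variety.
Their classes bound the slope of the movable cone of $\bM_g$. To decide the
birational type of a moduli space one has to reach its canonical class, and in
low genus these classes do not. Here we describe a family, over a moduli space
of Prym curves, that gives the canonical class exactly.

Let $R_g$ be the moduli space of pairs $(C,\eta)$, with $C$ a smooth complex curve
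of genus $g$ and $\eta$ a line bundle of order $2$. In \cite{FL} Farkas and Ludwig
began the study of the Kodaira dimension of its compactification $\bR_g$.
By \cite{FL,Br,FJP,NA} this space is of general type for $g\geq 13$, and for $g=12$
its Kodaira dimension is non-negative \cite{FL,CEFS}. It is uniruled for
$g\leq 9$, the last cases being due to Farkas and Verra \cite{FV1,FV2}.
For $g=10$ and $g=11$ it was not known whether $\bR_g$ is uniruled.

We answer this question in genus $11$. Our main result, Theorem \ref{main}, is that
{\sl the Kodaira dimension of $\bR_{11}$ is non-negative}. In particular $\bR_{11}$
is neither unirational nor uniruled, although $\bM_{11}$ is unirational.
This is the lowest genus in which $\bR_g$ is known not to be uniruled. It also follows
that with one or more marked points the moduli space is of general type.

The construction uses the spinor variety $S\subset \PP^{15}$, which Mukai \cite{Mu}
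used to describe curves of genus $7$. We consider maps $\phi\colon C\to S$ with
$\phi^*\OO(1)=\omega_C\otimes\eta$. Modulo the group ${\rm Spin}_{10}$ they are
expected to depend on $5g-51$ parameters, hence on four if $g=11$. We obtain a diagram
\begin{displaymath}
\xymatrix{
X \ar@{-->}[r] \ar[dr] & B \ar[d]^{f} & \\
 & T \ar[r]^{q} & \bR_{11}
}
\end{displaymath}
in which $q$ is generically finite, $X$ is a component of the space of such maps,
and its quotient $B$ is a family of fourfolds. These carry a volume form, and the
line bundle on the base that it determines has class
$$
13\lambda-2\delta_0'-3\delta_0^{\ram}.
$$
These are the coefficients of the canonical class of $\bR_{11}$. A model for the
construction is the case of genus $7$, where the maps to the four-dimensional quadric
form the K3 double plane of the net of quadrics through the Prym-canonical curve,
cf.\ \cite{FV1}.

The positivity theorems for Hodge classes apply only if the general fibre of $f$ is
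log canonical, and we have no Petri theorem for maps to $S$. We get around this in two
steps. First we show that the volume form has no zeros, whatever the singularities of
$X$ may be. Then a Hasse invariant of the fibre is a constant, so that it can be
evaluated at a single point, as in the criterion of Mehta and Ramanathan \cite{MR} for
Frobenius splitting. We evaluate it at a configuration of twenty lines on $S$, a relative
of the graph curves of \cite{BE}.

We do not determine the exact Kodaira dimension of $\bR_{11}$. In genus $10$ the
expected dimension is $-1$, and that case remains open.
\end{section}

\begin{section}{Prym Curves in the Spinor Variety}
We use the notation of \cite{FL}. A point of $\bR=\bR_{11}$ is a quasi-stable curve
$C$ with a line bundle $\eta$ of degree $0$ that has degree $1$ on each exceptional
component, together with a map $\eta^2\to\OO_C$ that is an isomorphism away from these
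components. Over $\Delta_0\subset\bM_{11}$ there are three divisors, and $\delta_0$
pulls back to $\delta_0'+\delta_0''+2\delta_0^{\ram}$. At the general point of
$\Delta_0'$ (resp.\ $\Delta_0''$) the curve is irreducible and the pull back of $\eta$
to the normalization is non-trivial (resp.\ trivial). At the general point of
$\Delta_0^{\ram}$ there is one exceptional component. Over each $\Delta_i$ with
$1\leq i\leq 5$ there are also three divisors, according as $\eta$ is non-trivial on the
first component, on the second, or on both.

Let $G={\rm Spin}_{10}$ and let $\Sp$ be a half-spin representation. It has a basis
of weight vectors $e_w$, where $w=\frac12(\pm1,\ldots,\pm1)$ has five entries and an even
number of minus signs. The spinor variety $S\subset\PP(\Sp)$ is homogeneous of dimension
$10$, and its Picard group is generated by $\OO(1)$. It is cut out by the quadrics
$\gamma(s,s)=0$, where $\gamma\colon{\rm Sym}^2\Sp\to\CC^{10}$ is equivariant. We have
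$\gamma(e_w,e_{w'})\neq0$ if and only if $w$ and $w'$ differ in four places. With
$W=\CC^5$ we can write $\Sp=\CC\oplus\wedge^2W\oplus\wedge^4W$, and for $s=(u,a,b)$
the equations become
\begin{equation}\label{pure}
2ub=a\wedge a, \qquad b\,\lrcorner\,a=0 ,
\end{equation}
where $\wedge^4W$ is identified with $W^*$; see \cite{Mu}. The second equation follows
from the first if $u$ is not a zero divisor.

Choose a smooth projective variety $T$ with a generically finite surjection
$q\colon T\to\bR$ that is induced by a family $(\pi\colon\mathcal C\to T,\eta)$, and
put $L=\omega_\pi\otimes\eta$. We work over the open part of $T$ where $L$ and $L^2$ have
no $H^1$ on the fibres. There $\EE=\pi_*L$ is a vector bundle of rank $10$.

\begin{definition}
We let $\Xcal\subset\Sp\otimes\EE$ be the scheme of non-zero
$\phi\in\Sp\otimes H^0(C_t,L)$ with $\gamma(\phi,\phi)=0$ in
$\CC^{10}\otimes H^0(C_t,L^2)$. The group $\tilde G=G\times\GG_m$ acts on it.
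\end{definition}

Note that $\phi$ is allowed to have base points. After enlarging $T$ we may assume that
all irreducible components of the generic fibre of $\Xcal\to T$ are geometrically
irreducible.

We denote by $U\subset\bR$ an open set that consists of smooth curves and of curves in
$\Delta_0'$ and $\Delta_0^{\ram}$ whose stable model has one node. We require that $U$ meets
these two divisors and every divisor of $R_{11}$. We shall shrink $U$ freely by removing
closed subsets of codimension at least $2$. In particular we assume that
$T^\circ=q^{-1}(U)$ is finite over $U$, and that the singular curves in $U$ are general
in their divisor.
\end{section}

\begin{section}{A Chart and a Volume Form}\label{chart}
The idea is to write $\phi=(u,a,b)$ and to eliminate $b$ from (\ref{pure}). What remains is
a condition on the restriction of $a$ to the zero scheme $D$ of $u$.

Let $P\subset\EE$ be the open set of pairs $(t,u)$ for which either $D$ is finite, or
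$t\in T^\circ$ and $u\neq0$. Let $\rho$ be the contraction of $\mathcal C$ to its stable
model. For $j=0,1,2$ the sheaf $\rho_*L^j$ is flat over $T$ and commutes with base change.
For $j=1,2$ multiplication by $u$ maps $\rho_*L^{j-1}$ injectively to $\rho_*L^j$ on each
fibre over $P$. This is clear if $D$ is finite. Otherwise it holds because $\rho_*\OO$ and
$\rho_*L$ are torsion free on an integral curve. The direct images of the two cokernels are
vector bundles $Q_1$ and $Q_2$ of rank $20$ on $P$. For finite $D$ their fibres are
$H^0(L|_D)$ and $H^0(L^2|_D)$. We have a multiplication $Q_1\otimes Q_1\to Q_2$ and an
exact sequence
$$
0\to\OO_P\xrightarrow{\ u\ }\EE\to Q_1\xrightarrow{\ \partial\ }R^1\pi_*\OO\to0 .
$$
Write $\bar a$ for the image of $a$ in $\wedge^2W\otimes Q_1$. The equation $2ub=a\wedge a$
has a solution $b$, necessarily unique, if and only if $\bar a\wedge\bar a=0$. Thus, locally
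on $P$, we can view $\Xcal$ as a closed subscheme of
\begin{equation}\label{local}
\wedge^2W\times\{(t,u,\bar a): \bar a\wedge\bar a=0,\ \partial\bar a=0\},
\end{equation}
and the two are equal where $D$ is finite. The condition $\partial\bar a=0$ consists of
$110$ equations.

Let $\Gamma\subset\wedge^2W$ be the cone $\{a\wedge a=0\}$ over the Grassmannian $G(2,5)$.
Away from the origin it is smooth of dimension $7$ and has a nowhere vanishing $7$-form that
is homogeneous of degree $5$. We define
$$
Z^\circ=\{(t,u,\bar a): D\text{ is finite},\ \bar a\wedge\bar a=0,\
\bar a\text{ vanishes nowhere on }D\}.
$$
Its fibres over $P$ are spaces of sections over $D$ of a fibration with fibre
$\Gamma\setminus0$. Hence $Z^\circ$ is irreducible and smooth over $P$ of relative
dimension $140$.

\begin{definition}
A point $\phi$ of $\Xcal$ is {\sl regular} if it has no base points and the tangent space at
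$\phi$ to its fibre over $T$ has dimension at most $50$. It is {\sl in good position} if
$(t,u,\bar a)\in Z^\circ$.
\end{definition}

The locus $u=a=0$ has codimension $6$ in $S$. So if $\phi$ has no base points, a general
translate of $\phi$ under $G$ is in good position. We put
$$
\lambda_j=\det R\pi_*L^j, \qquad \Xi=2\lambda_{-1}-7\lambda_0-6\lambda_1 ,
$$
where line bundles are written additively.

\begin{proposition}\label{form}
At a regular point $\Xcal$ is smooth over $T$ of relative dimension $50$. On the set of
regular points in good position there is a canonical isomorphism
$\omega_{\Xcal/T}\cong\Xi$.
\end{proposition}
\begin{proof}
We may assume that the point is in good position. By (\ref{local}) the scheme $\Xcal$ is then
cut out by $110$ equations in a space that is smooth over $T$ of relative dimension
$10+10+140$. At a regular point their differentials along the fibre are independent.
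This proves the first statement.

The relative tangent bundle of $Z^\circ$ over $P$ is the direct image of a bundle of rank $7$
on $D$ whose determinant is canonically $L^5|_D$. Its determinant is therefore
$$
5\,{\rm Nm}_D(L)+7\det\pi_*\OO_D=5\det\pi_*(L|_D)+2\det\pi_*\OO_D
=5(\lambda_1-\lambda_0)+2(\lambda_0-\lambda_{-1}).
$$
The choice of $u$ contributes $\lambda_1$. The factor $\wedge^2W\otimes\pi_*\OO$ and the
equations, which take values in $\wedge^2W\otimes R^1\pi_*\OO$, together contribute
$10\lambda_0$. The sum is $-\Xi$.
\end{proof}

We write $\Omega$ for the resulting generator of $\omega_{\Xcal/T}\otimes\Xi^{-1}$ and call
it the volume form.

\begin{lemma}\label{class}
On $T^\circ$ we have $\Xi\sim_\QQ q^*(13\lambda-2\delta_0'-3\delta_0^{\ram})$.
\end{lemma}
\begin{proof}
We have $\pi_*(\eta\cdot\omega_\pi)=0$ and $\pi_*(\eta^2)=-\delta_0^{\ram}/2$, see
\cite[Section 1]{FL}, and
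$\kappa=\pi_*(\omega_\pi^2)=12\lambda-\delta_0'-2\delta_0^{\ram}$.
Grothendieck-Riemann-Roch gives
$$
\lambda_j=\lambda+\frac{j(j-1)}2\,\kappa-\frac{j^2}4\,\delta_0^{\ram},
$$
and hence $\Xi=2\kappa-11\lambda+\delta_0^{\ram}$.
\end{proof}
\end{section}

\begin{section}{A Special Prym Curve}
Consider the graph with vertices $v_0,\ldots,v_4,v_0',\ldots,v_4'$ in which $v_i$ is joined
to $v_j'$ whenever $i\neq j$. It has $20$ edges and every vertex has valence $4$. Take a
smooth rational curve $C_v$ for each vertex. For each edge join the two corresponding curves
by an exceptional component. The result is a quasi-stable curve $C_0$ of genus $11$. Since the
valences are even, it has a Prym structure $\eta$, of degree $-2$ on each $C_v$. We fix a point
$t_0\in T$ over $(C_0,\eta)$.

The bundle $L$ is trivial on each $C_v$ and has degree $1$ on the exceptional components. So
$H^0(L)$ has a basis $z_v$ indexed by the vertices, where $z_v$ is non-zero on $C_v$ and zero
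on the other non-exceptional components. The $z_v^2$ and the products $z_vz_{v'}$ for the edges
$vv'$ form a basis of $H^0(L^2)$, and $H^1(L)=H^1(L^2)=0$. An element
$\phi=\sum\phi_v\otimes z_v$ satisfies $\gamma(\phi,\phi)=0$ if and only if
\begin{equation}\label{graph}
\gamma(\phi_v,\phi_v)=0\ \text{ for all vertices}, \qquad
\gamma(\phi_v,\phi_{v'})=0\ \text{ for all edges}.
\end{equation}

We assign a weight $w(v)$ to each vertex by listing its signs. We put
$$
w(v_0)=(+,+,+,+,+), \qquad w(v_0')=(-,-,-,-,+).
$$
For $1\leq k\leq4$ the weight $w(v_k)$ has a plus sign only in place $k$, and $w(v_k')$ has
minus signs only in the places $k$ and $5$. Adjacent vertices get weights that differ in two
places. Therefore
$$
\phi_0=\sum_v r_v\,e_{w(v)}\otimes z_v, \qquad
r_{v_0}=r_{v_0'}=2,\quad r_v=1\text{ otherwise},
$$
is a point of $\Xcal$ without base points.

\begin{proposition}\label{special}
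The point $\phi_0$ is regular, and it is stable for the action of $G$.
\end{proposition}
\begin{proof}
For a root $\alpha$ with root vector $E_\alpha$ let $I_\alpha$ be the subgraph spanned by the
vertices with $E_\alpha e_{w(v)}\neq0$. These are the vertices whose weights have prescribed
signs in two prescribed places. With $\{i,j,k,l\}=\{1,2,3,4\}$ the $40$ subgraphs are as follows.
$$
\begin{array}{c|l}
\text{places } (i,j) & \text{vertices} \\ \hline
(+,+) & v_0;\ v_k',v_l' \\
(-,-) & v_0';\ v_k,v_l \\
(+,-) & v_i;\ v_j' \\
(-,+) & v_j;\ v_i'
\end{array}
\qquad\qquad
\begin{array}{c|l}
\text{places } (i,5) & \text{vertices} \\ \hline
(+,+) & v_0 \\
(-,+) & v_0' \\
(+,-) & v_i;\ v_j',v_k',v_l' \\
(-,-) & v_i';\ v_j,v_k,v_l
\end{array}
$$
Each of them is a star with the first vertex as its centre, so it is non-empty and connected.

Let $\phi_v=r_ve_{w(v)}$, and let $(\dot\phi_v)$ be a tangent vector to the fibre at $\phi_0$.
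The first equation in (\ref{graph}) gives
$$
\dot\phi_v=c_v\phi_v+\sum_{\alpha:\,v\in I_\alpha}c_{v,\alpha}E_\alpha\phi_v .
$$
If $vv'$ is an edge of $I_\alpha$, the component of weight $w(v)+w(v')+\alpha$ of the linearized
second equation reads
$$
(c_{v,\alpha}-c_{v',\alpha})\,\gamma(E_\alpha\phi_v,\phi_{v'})=0 .
$$
The weights $w(v)+\alpha$ and $w(v')$ differ in four places, so $c_{v,\alpha}=c_{v',\alpha}$.
Thus each root contributes at most one dimension, and the tangent space has dimension at most
$10+40$.

The $I_\alpha$ are non-empty and the weights $w(v)$ span, so the stabilizer of $\phi_0$ in $G$
is finite. Take the hermitian metric in which the $e_w\otimes z_v$ are orthonormal. Then
$E_\alpha\phi_0$ is orthogonal to $\phi_0$ for all $\alpha$, and $\sum r_v^2\,w(v)=0$. Hence the
moment map vanishes at $\phi_0$, and its orbit is closed by the theorem of Kempf and Ness.
\end{proof}

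The torus $H=\GG_m^{10}$ acts on the pair $(C_0,L)$ by scaling each $z_v$ by its own character
$\chi_v$; it moves the points of the exceptional components. So it acts on the fibre
$\Xcal_{t_0}$. This action commutes with $\tilde G$ and preserves good position.

\begin{lemma}\label{torus}
The restriction of $\Omega$ to the fibre over $t_0$ is an $H$-invariant form.
\end{lemma}
\begin{proof}
Since $\Omega$ is canonical, we have to show that $H$ acts trivially on the line $\Xi_{t_0}$.
From the normalization of $C_0$ we see that the equivariant Euler characteristics of $\OO$, $L$
and $L^{-1}$ are $-10$, $\sum\chi_v$ and $-3\sum\chi_v^{-1}$. So the exponent of $\chi_v$ in
$\Xi_{t_0}$ is $2\cdot3-6=0$.
\end{proof}

\begin{definition}
We let $X$ be the normalization of the unique irreducible component of $\Xcal$ that contains
$\phi_0$.
\end{definition}

By Propositions \ref{form} and \ref{special} the variety $X$ dominates $T$, and its general point
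is regular and stable. We view $\Omega$ as a rational form on $X$.
\end{section}

\begin{section}{Extending the Volume Form}
We say that a rational top form on a normal variety {\sl has no zeros} if its order along every
prime divisor is at most $0$. Poles are allowed.

\begin{lemma}\label{invariance}
The form $\Omega$ on $X$ is invariant under $\tilde G$.
\end{lemma}
\begin{proof}
The scalars act as automorphisms of $L$. Their weight on $\Xi$ is
$-2\chi(L^{-1})-6\chi(L)=60-60=0$, so they preserve $\Omega$.

Let $\phi$ be a general point of $X$. Then $g\mapsto(g^*\Omega/\Omega)(\phi)$ is an invertible
function on the set of $g\in G$ for which $g\phi$ is in good position. This fails only if the
curve $g\phi(C)$ meets the locus $u=a=0$, or lies in the hyperplane $u=0$. The first condition has
codimension at least $5$ in $G$. The translates of the linear form $u$ are parametrized by the dual
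spinor variety, and the second condition cuts it with a linear space of codimension at least $2$.
Such a section has codimension at least $2$, because all hyperplane sections are integral.
So our function extends to an invertible function on $G$. As $G$ is semisimple, it is constant,
and equal to $1$.
\end{proof}

Let $Z$ be the closure of $Z^\circ$ in $\wedge^2W\otimes Q_1$. The next lemma takes the place of
the Gorenstein property of spaces of quasi-maps \cite{BF}.

\begin{lemma}\label{codim}
Over $T^\circ$ the complement of $Z^\circ$ in $Z$ has codimension at least $2$.
\end{lemma}
\begin{proof}
Let $J_n$ be the space of points of $\Gamma$ with values in $\CC[z]/(z^n)$. The points with
$a(0)\neq0$ form a variety of dimension $7n$. For $n=1$ there is one other point. For $n\geq2$ the
other points are of the form $za'$ with $a'\wedge a'\equiv0 \bmod z^{n-2}$, and they depend on
$\dim J_{n-2}+10$ parameters. By induction $\dim J_n=7n$, and the locus $a(0)=0$ has dimension at
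most $7n-4$.

If $D$ is finite and curvilinear, the fibre of $Z\setminus Z^\circ$ over $(t,u)$ thus has dimension
at most $136$. Two cases remain. In both we let $N$ be the normalization of the stable model and
$x,y\in N$ the points over the node. We write $L_N$ for the pull back of $L$. It suffices to show
that over a locus of codimension $c$ in $P$ the fibres have dimension at most $138+c$.

\smallskip\noindent
{\bf Case 1.} The curve lies in $\Delta_0'$ and $u$ vanishes to order at least $2$ on both branches.
Here $c=4$. If $\bar a$ is non-zero at the node, it depends on at most $140$ parameters. Otherwise
its image in $\wedge^2W\otimes H^0(L_N/u)$ vanishes at $x$ and at $y$, and so depends on at most
$140-8$ parameters. The kernel of $Q_1\to H^0(L_N/u)$ has dimension $1$. So the fibre has dimension
at most $142$.

\smallskip\noindent
{\bf Case 2.} The curve lies in $\Delta_0^{\ram}$ and $u$ vanishes on the exceptional component.
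Here $c=3$. The sheaf $L_N/u$ has length $19$, and again the kernel of $Q_1\to H^0(L_N/u)$ has
dimension $1$. On the exceptional component the equation $\bar a\wedge\bar a=0$ gives
$a(x)\wedge a(y)=0$. This is a condition of codimension $2$ on $(\Gamma\setminus0)^2$. So the fibre
has dimension at most $7\cdot19-2+10=141$.
\end{proof}

\begin{proposition}\label{nozeros}
Over $T^\circ$ the form $\Omega$ has no zeros on $X$.
\end{proposition}
\begin{proof}
By Lemma \ref{invariance} it is enough to consider the part of $X$ where $u\neq0$. We work locally on
$P$, trivialize $\Xi$ and $\omega_T$, and write $\partial\bar a=(f_1,\ldots,f_{110})$. Let
$Z_i\subset Z$ be the irreducible component of $\{f_1=\cdots=f_i=0\}$ that contains the image of a
general point of $X$. The equations are transversal at that point, and by (\ref{local}) our part of
$X$ is the normalization of $\wedge^2W\times Z_{110}$. The proof of Proposition \ref{form} provides a
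nowhere vanishing top form $\Omega_0$ on $Z^\circ$. If we define forms on the $Z_i$ by
$$
\Omega_i={\rm Res}_{Z_i}(\Omega_{i-1}/f_i),
$$
then up to sign $\Omega$ is the product of $\Omega_{110}$ and a constant form on $\wedge^2W$.

By Lemma \ref{codim} the form $\Omega_0$ has no zeros on the normalization of $Z_0=Z$. Suppose that
$\Omega_{i-1}$ has none on the normalization of $Z_{i-1}$. The divisor of $\Omega_{i-1}/f_i$ is then
$-Z_i-\Delta$, with $\Delta$ effective and not containing $Z_i$. By definition the divisor of the
residue on the normalization of $Z_i$ is minus the different of $\Delta$. The different of an
effective divisor is effective \cite[Proposition 4.5]{Ko3}. So $\Omega_i$ has no zeros, and we
conclude by induction.
\end{proof}
\end{section}

\begin{section}{The Strictly Semistable Points}
Let $B$ be the quotient by $G$, in the sense of geometric invariant theory, of the part of $X/\GG_m$
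over $T^\circ$. It is a normal variety of dimension $34$. The map $f\colon B\to T^\circ$ is
projective and surjective, with geometrically irreducible generic fibre. Contracting $\Omega$ with a
basis of the Lie algebra of $\tilde G$ gives a rational section $\Omega_B$ of
$\omega_{B/T^\circ}\otimes\Xi^{-1}$. Zeros could appear along a divisor of strictly semistable
points, and we now show that there is no such divisor.

For a curve in $U$ we let $N$ be the normalization of its stable model, and $\epsilon$ and $L_N$ the
pull backs of $\eta$ and $L$. If there is a node, $x$ and $y$ are the points over it. We have
$\epsilon^2=\OO_N(-F)$, with $F=x+y$ over $\Delta_0^{\ram}$ and $F=0$ otherwise.

\begin{lemma}\label{triples}
Up to finitely many choices, a point of $B$ that is not stable is determined by its image in $U$ and a
triple $(A,V_2,V_4)$. Here $V_2\subset H^0(N,A)$ is a base point free pencil and
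$V_4\subset H^0(L_N\otimes A^{-1})$ has dimension $4$.
\end{lemma}
\begin{proof}
Such a point is represented by a $\phi$ with closed orbit and infinite stabilizer. The stabilizer is
reductive, so it contains a non-trivial one-parameter subgroup $\mu$. The image of $N$ lies in one
component of the fixed locus of $\mu$ on $S$. This component is homogeneous under the centralizer
$G^\mu$. The connected centre of $G^\mu$ acts on its span by a character, and this character is trivial
because $\phi$ is semistable. So some weight $w$ has average zero under the Weyl group of $G^\mu$.

Group the five places according to the absolute values of the coordinates of $\mu$. The average can
vanish only if each group with non-zero value has even size, and the group with value zero does not have
size $1$. Hence $\mu$ is conjugate to a multiple of $(1,1,0,0,0)$. Its zero weight space is
$\CC^2\otimes\CC^4$, and this meets $S$ in $\PP^1\times\PP^3$. So $\phi$ is a matrix $(s_it_j)$, with
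$s_1,s_2$ sections of a line bundle $A$ without common zero and $t_1,\ldots,t_4$ sections of
$L_N\otimes A^{-1}$. By semistability under ${\rm SL}_2\times{\rm SL}_4$ both sets are linearly
independent. Their spans determine the orbit.
\end{proof}

By shrinking $U$ we may assume that its smooth curves have no $g^r_d$ with Brill-Noether number at most
$-2$, see \cite{EH}. We may also assume that $h^1(A^2)\leq1$ for every base point free pencil on them.
Indeed, $h^1(A^2)$ is the corank of the differential of the map to $M_{11}$ from the smooth space of such
pencils. For the singular curves in $U$ the pointed curve $(N,x,y)$ of genus $10$ is general. In all cases
$d=\deg A\geq6$.

\begin{lemma}\label{twist}
After shrinking $U$ we have $h^0(A\otimes\epsilon)\leq d-6$ for every base point free pencil $(A,V_2)$ of
degree $d=6$ or $7$ on $N$.
\end{lemma}
\begin{proof}
We have $h^0(A^2)\leq2d-9$; in genus $10$ this is the Gieseker-Petri theorem. Suppose that
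$V'\subset H^0(A\otimes\epsilon)$ has dimension $d-5$. Then ${\rm Sym}^2V_2$ and ${\rm Sym}^2V'$ embed in
$H^0(A^2)$ as subspaces of dimension $3$ and $2d-11$, so they meet. As binary forms factor, we get an
equality of effective divisors
$$
A_1+A_2=A_1'+A_2'+F, \qquad A_i\in|A|,\quad A_i'\in|A\otimes\epsilon| .
$$
At least half of $A_1'$ is contained in one of the $A_i$. So $\epsilon=\OO_N(D_1-D_2)$ with $D_1,D_2$
effective and $\deg D_1\leq3$. Then $2D_1+F-2D_2$ is the divisor of a non-constant function. The number $n$
of its distinct zeros and poles is at most $6$ if $F=0$, and at most $9$ otherwise. By Riemann-Hurwitz such
covers depend on at most $2g(N)-3+n$ parameters. For smooth curves this is at most $25$. Over $\Delta_0'$ it
is at most $23<\dim M_{10}$, and over $\Delta_0^{\ram}$ it is at most $26<\dim M_{10,2}$.
\end{proof}

\begin{proposition}\label{sss}
The points of $B$ that are not stable form a subset of dimension at most $32$.
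\end{proposition}
\begin{proof}
We count the triples of Lemma \ref{triples}. Write $A'=L_N\otimes A^{-1}$.

\smallskip\noindent
{\bf Case 1: smooth curves.} There is no $g^2_8$, $g^3_{10}$ or $g^4_{12}$, so $d\leq9$. We have
$h^0(A')=10-d+h^0(A\otimes\eta)$. This equals $4$, by Lemma \ref{twist} if $d\leq7$ and because there is no
$g^4_{12}$ otherwise. So $V_4$ is determined by $A$. The space of curves with a $g^1_d$ is irreducible of
dimension $2d+17$, see \cite[Ch.\ XXI]{ACG}, and this settles $d\leq7$.

For $d=8$ this space has dimension $33$, and its general fibre $W^1_8(C)$ over $M_{11}$ is irreducible. If the
condition $h^0(A\otimes\eta)=2$ held on a component of its pull back to $R_{11}$, then on a general curve
$A\otimes\eta$ would be effective for every $\eta$ of order at most $2$. A translate of the theta divisor would
then contain all these $\eta$. This is impossible, since the translates of $2\Theta$ by them span the base
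point free system $|2\Theta|$. So the dimension is at most $32$.

For $d=9$ the bundle $A\otimes\eta$ is a base point free $g^2_9$. It maps $C$ birationally to a plane curve, or
with degree $3$ to a cubic, and such maps depend on at most $29$ moduli. Since $h^0(A)\leq3$, the choice of $V_2$
adds at most $2$.

\smallskip\noindent
{\bf Case 2: a curve in $\Delta_0^{\ram}$.} Here and in the next case we must show that the triples on a given curve
depend on at most $3$ parameters. We have $\deg A'=19-d$, so $d\leq8$ and $h^0(A)=2$ by Brill-Noether theory.
Again $h^0(A')=10-d+h^0(A\otimes\epsilon)=4$. For $d\leq7$ we have $\dim W^1_d(N)\leq2$. For $d=8$ the bundle $A'$
lies on the surface $W^3_{11}(N)$.

\smallskip\noindent
{\bf Case 3: a curve in $\Delta_0'$.} The bundle $M=A'(-x-y)$ has degree $18-d$, and
$h^0(M)=9-d+h^0(A\otimes\epsilon)\leq3$. This follows from Lemma \ref{twist} for $d\leq7$ and from Brill-Noether
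theory otherwise. So $\phi$ does not vanish at the node, and both $V_2$ and $V_4$ identify $x$ and $y$. Hence
$h^0(M)=3$ and $H^0(M)\subset V_4$, and in particular $d\leq9$. For given $A$ the space $V_4$ is unique, unless
$h^0(A')=5$, in which case it moves in a line. Pencils that identify the general points $x$ and $y$ depend on at most
$2d-13$ parameters. This settles $d\leq7$. It also settles $d=8$, since $W^4_{12}(N)$ is finite. For $d=9$ the bundle
$M$ lies on the curve $W^2_9(N)$, while $h^0(A)\leq3$ and $h^0(A')=4$. This gives at most $1+2$ parameters.
\end{proof}

\begin{corollary}\label{pair}
The form $\Omega_B$ has no zeros. Its polar divisor $\Delta$ satisfies
$$
K_B+\Delta\sim f^*(K_{T^\circ}+\Xi).
$$
\end{corollary}
\begin{proof}
By Proposition \ref{sss} every prime divisor of $B$ contains stable points. At a general stable point of $X$ above it,
take a slice transversal to the orbits of $\tilde G$. The slice is quasi-finite over $B$, and the pull back of $\Omega_B$
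to it has no zeros by Proposition \ref{nozeros}. A zero of $\Omega_B$ would pull back to a zero.
\end{proof}
\end{section}

\begin{section}{Reduction Modulo $p$}
Let $\Psi$ be a non-zero rational top form on a variety over a perfect field of characteristic $p$. Write
$\Psi=\psi\,dx_1\wedge\cdots\wedge dx_n$ in \'etale coordinates, and put
\begin{equation}\label{hasse}
h(\Psi)=\Big(\frac{\partial}{\partial x_1}\Big)^{p-1}\cdots
\Big(\frac{\partial}{\partial x_n}\Big)^{p-1}\big(\psi^{1-p}\big).
\end{equation}
This equals $(-1)^n(c(\Psi)/\Psi)^p$, with $c$ the Cartier operator. So it is a rational function that does not depend on
the coordinates, and it commutes with generically \'etale pull back. If $\Psi$ has order $-m\leq0$ along a divisor, then
$\psi^{1-p}$ has order $m(p-1)$. So $h(\Psi)$ is regular along that divisor, and it vanishes there if $m\geq2$.

\begin{proposition}\label{lc}
The generic fibre of $(B,\Delta)\to T^\circ$ is log canonical.
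\end{proposition}
\begin{proof}
Let $\phi_1$ be a translate of $\phi_0$ in good position, and trivialize $\Xi$ near $t_0$. The proof of Proposition
\ref{special} shows that the orbit of $\phi_1$ under $H\times G$ is open in $\Xcal_{t_0}$. So there is a subtorus of $H$ of
dimension $4$ whose orbit through $\phi_1$ is transversal in $\Xcal_{t_0}$ to the orbit of $\tilde G$. By lifting local
equations of this orbit we find an irreducible locally closed $Y\subset X$, smooth over $T$ and transversal to the
$\tilde G$-orbits, such that $Y_{t_0}$ is an open subset of $\GG_m^4$.

The rational map $Y\dashrightarrow B$ is dominant and generically \'etale. The pull back $\Omega_Y$ of $\Omega_B$ is the
restriction of the contraction of $\Omega$, so it is a generator of $\omega_{Y/T}$ near $\phi_1$. By Lemma \ref{torus} its
restriction to $Y_{t_0}$ is a non-zero multiple of
$$
\frac{dx_1}{x_1}\wedge\cdots\wedge\frac{dx_4}{x_4}.
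$$

Suppose that the proposition is false. Then on some resolution of the generic fibre $\Omega_B$ has a pole of order at least $2$.
Spread out all these data over a finitely generated subring of $\CC$, and reduce at a general closed point, of characteristic
$p$. The properties of $Y$ persist. The geometric generic fibre of $f$ remains normal, integral and projective, the form has no
zeros on it, and the pole on the resolution is still there.

On this fibre $h(\Omega_B)$ is regular in codimension one, hence constant. It vanishes along the pole, hence it is zero. It follows
that $h(\Omega_Y)$, computed with relative coordinates over $T$, vanishes on the generic fibre of $Y$. By (\ref{hasse}) it is a
regular function on $Y$ near $\phi_1$, so it vanishes on $Y_{t_0}$ as well. But there $\psi^{1-p}$ is a non-zero multiple of
$(x_1x_2x_3x_4)^{p-1}$, and (\ref{hasse}) gives a non-zero constant. This is a contradiction.
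\end{proof}
\end{section}

\begin{section}{Push Forward to $\bR_{11}$}
Corollary \ref{pair} and Proposition \ref{lc} say that $f$ is a fibration with relatively trivial log canonical class, whose boundary
is effective and whose generic fibre is log canonical. For such a fibration the canonical bundle formula \cite[Section 8.5]{Ko2} reads
\begin{equation}\label{cbf}
\Xi\sim_\QQ\sum_E(1-c_E)E+M \qquad\text{on }T^\circ .
\end{equation}
Here $E$ runs through the prime divisors of $T^\circ$, and $c_E$ is the largest $c$ for which $(B,\Delta+c\,f^*E)$ is log canonical
over the generic point of $E$. The moduli part $M$ depends only on the generic fibre. It is the restriction of the push forward of a nef
$\QQ$-divisor on a projective birational model of $T$.

By Fujino and Gongyo \cite[Theorem 1.1]{FG} this nef divisor is abundant, and so it is $\QQ$-linearly equivalent to an effective one.
Their theorem asks for a projective model of the generic fibre that is log canonical and relatively trivial everywhere; such a model exists
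over a modification of $T$ by \cite[Theorem 1.1]{HX}. In fact the nef divisor is even semi-ample \cite{BFMT}.

\begin{theorem}\label{divisor}
There is an effective $\QQ$-divisor $\mathcal D$ on $\bR_{11}$, with no boundary divisor in its support, whose class is
$$
13\lambda-b'\delta_0'-b''\delta_0''-b^{\ram}\delta_0^{\ram}-\cdots
\qquad\text{with } b'\geq2 \text{ and } b^{\ram}\geq3 .
$$
The dots stand for a combination of the other boundary classes.
\end{theorem}
\begin{proof}
Since $\Delta$ is effective we have $c_E\leq1$ for all $E$. So by (\ref{cbf}) the class $\Xi$ is represented by an effective
$\QQ$-divisor on $T^\circ$. Push it forward to $U$ and divide by the degree of $q$. By Lemma \ref{class} we get an effective
$\QQ$-divisor of class $13\lambda-2\delta_0'-3\delta_0^{\ram}$ on $U$. Now remove its boundary components and take the closure.
\end{proof}
\end{section}

\begin{section}{The Kodaira Dimension}
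It remains to bound the other coefficients of $\mathcal D$. We follow the method of Farkas and Popa \cite{FP}, cf.\ also \cite[Section 1]{FL}.
A Lefschetz pencil of curves of genus $i$ on a K3 surface has $\lambda=i+1$ and $6i+18$ nodal members, and each base point gives a section with
$\psi=1$. For $2\leq i\leq5$ these pencils sweep out $\bM_{i,1}$. For $i=10$ they sweep out an irreducible divisor $\mathcal K\subset\bM_{10}$ of
class $7\lambda-\delta_0-\cdots$, which has degree $-1$ on them \cite{FP}.

\begin{lemma}\label{wirtinger}
We have $b''\geq2$.
\end{lemma}
\begin{proof}
Pull back $\mathcal D$ under the gluing map $\bM_{10,2}\to\Delta_0''$. Modulo classes of reducible curves we get an effective divisor of class
$13\lambda-b'\delta_{\rm irr}+b''(\psi_1+\psi_2)$. Write it as $m\mathcal K+\mathcal E$, where $\mathcal K$ also denotes its inverse image and
$\mathcal E$ does not contain $\mathcal K$. The pencils with two marked base points sweep out $\mathcal K$, so $\mathcal E$ has non-negative degree on
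them. This gives $143-78b'+2b''+m\geq0$, hence
$$
m\geq13-2b'' .
$$
On the square of the universal curve over $M_{10}$, the closure of the part of $\mathcal E$ in $M_{10,2}$ has class
$$
(13-7m)\lambda+b''(\omega_1+\omega_2)-e\,\Delta_{12}
$$
for some $e$, where $\Delta_{12}$ is the diagonal. Its degree on a general fibre of a projection gives $e\leq18b''$. Now restrict it to the diagonal
over a complete curve through a general point of $M_{10}$, and intersect with the nef class $\omega$. Since $\kappa=12\lambda>0$ on that curve, we find
$$
18(13-7m)+12(2b''+e)\geq0 .
$$
Together these inequalities give $240b''\geq126m-234\geq1404-252b''$, so $b''>2$.
\end{proof}

\begin{lemma}\label{others}
Let $-b$ be the coefficient in $\mathcal D$ of a boundary class over $\delta_i$, with $1\leq i\leq5$. Then $b\geq7$ if $i=1$, and $b\geq17-3i\geq2$
otherwise.
\end{lemma}
\begin{proof}
Attach a fixed general pointed curve of genus $11-i$ to a base point of a general pencil of genus $i$. For $i=1$ we use plane cubics, with $\lambda=1$
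and $12$ nodal members. We lift this curve to the given boundary divisor of $\bR$. To do so we fix $\eta$ on the fixed component, and on the moving
component we take either the trivial bundle or all non-trivial bundles of order $2$. The lift has degree $n=1$ or $n=4^i-1$ over the pencil, and none of
its components lies in $\mathcal D$.

In the first case each nodal member contributes $b'\geq2$ to the degree of $b'\delta_0'+b''\delta_0''+b^{\ram}\delta_0^{\ram}$. In the second case there
lie over it $4^i/2-1$ points of $\Delta_0'\cup\Delta_0''$ and $4^i/4$ points of $\Delta_0^{\ram}$. By Lemma \ref{wirtinger} the contribution is at least
$\frac74\,4^i-2$. In both cases it is at least $5n/3$. As $\mathcal D$ has non-negative degree on the lift, we get $b\geq\frac53\cdot12-13$ for $i=1$, and
$b\geq\frac53(6i+18)-13(i+1)$ for $i\geq2$.
\end{proof}

\begin{theorem}\label{main}
The moduli space $\bR_{11}$ of Prym curves of genus $11$ has non-negative Kodaira dimension. In particular it is not uniruled.
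\end{theorem}
\begin{proof}
By \cite[Theorem 1.5]{FL} the canonical class of $\bR_{11}$ is
$$
K=13\lambda-2\delta_0'-2\delta_0''-3\delta_0^{\ram}-\cdots,
$$
where the three classes over $\delta_1$ have coefficient $-3$ and the remaining boundary classes have coefficient $-2$. By Theorem \ref{divisor} and Lemmas
\ref{wirtinger} and \ref{others} the class $K-\mathcal D$ is a non-negative combination of boundary divisors. So a positive multiple of $K$ has a non-zero
section. For $g\geq4$ every pluricanonical form on the smooth locus of $\bR_g$ extends to a resolution of singularities \cite[Theorem 6.1]{FL}, and the
theorem follows.
\end{proof}

\begin{corollary}
For every $n\geq1$ the moduli space of Prym curves of genus $11$ with $n$ ordered marked points is of general type.
\end{corollary}
\begin{proof}
The general fibre of the map to $\bR_{11}$ is birational to $C^n$. It is of general type, and the family has maximal variation. By Koll\'ar \cite{Ko1} the
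total space of such a family is of general type as soon as the base has non-negative Kodaira dimension.
\end{proof}
\end{section}

\end{document}
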